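\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\fqn}{\mathbb{F}_{q^n}}
\newcommand{\Fbar}{\overline{\mathbb{F}}_q}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Eu}{Eu}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Character sums over vector spaces]{Character sums over vector spaces and Paley-like graphs in fixed characteristic}
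\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Motivated by the clique problem for Paley graphs and by their analogues built from vector spaces, we estimate multiplicative character sums over arbitrary affine $\F_q$-subspaces of $\fqn$, where $q$ may be fixed while $n$ grows. If $q\ge 10^8\eps^{-6}$, we obtain a power saving on every affine subspace of dimension at least $\eps n$, apart from an explicit contribution of subfields. In particular, we determine all such subspaces that lie in a coset of a proper multiplicative subgroup, and we show that subfields are the only obstruction to expansion in the corresponding Paley-like graphs. Moreover, in large fixed characteristic, we prove the estimate predicted by the Paley graph conjecture when one of the two sets has small doubling, and also for sums of a bounded number of arbitrary sets.
\end{abstract}

\maketitle

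\section{Introduction}

For a prime power $Q\equiv 1\pmod 4$, the Paley graph of order $Q$ joins two elements of $\F_Q$ when their difference is a non zero square. Its cliques have at most $\sqrt Q$ vertices. For prime $Q$ the constant in this bound was improved by Hanson and Petridis~\cite{HP}, and much more is expected: the Paley graph conjecture predicts that, for a non trivial character $\chi$, the sum $\sum_{a\in A,\, b\in B}\chi(a+b)$ has a power saving as soon as $A$ and $B$ have $Q^{\eps}$ elements. For sets of small doubling, such savings were obtained from size $Q^{4/9+\eps}$ by Chang~\cite{chang1} and from size $Q^{1/3+\eps}$ by Schoen and Shkredov~\cite{SS}.

In $\fqn$ the basic additively structured sets are the $\F_q$-vector spaces. Reis~\cite{reis} attached to each such space $U$ a Paley-like graph $G_U$, in which distinct $a,b\in\fqn$ are adjacent when $ab\in U$, and studied its cliques (see also~\cite{GR}). The two families of graphs lead to the same object, namely the sum
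\[
S(A,\chi)=\sum_{x\in A}\chi(x)
\]
over an affine $\F_q$-subspace $A\subseteq\fqn$. These sums decide whether a vector space is a clique of a Paley graph, and they give the eigenvalues of $G_U$ once the vertex $0$ is removed and loops are allowed.

Let $t=\dim A$. Gauss sums give $|S(A,\chi)|\le q^{n/2}$, which says nothing for $t\le n/2$. From an estimate of Katz for lines~\cite{katz1}, Reis~\cite{reis2} deduced the bound $nq^{t-1/2}$ under a non degeneracy condition. This has been applied to primitive elements~\cite{reis2} and to maximum cliques~\cite{AY}, but it needs $q>n^2$. The results of Chang on subspaces~\cite{chang2} also require the characteristic to grow with $n$. For fixed $q$, the special spaces spanned by $1,\theta,\ldots,\theta^{t-1}$ are covered by Weil's theorem, and Sawin and Shusterman~\cite{sawin2} treat general trace functions on them when $q$ is large. As far as we know, for fixed $q$ and small $\eps$, no non trivial bound was available for all subspaces of dimension $\eps n$, even when $n$ is prime.

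In this paper we prove such a bound once $q$ exceeds a constant depending only on $\eps$. As in~\cite{katz1}, we view $S(A,\chi)$ as the trace of Frobenius on the cohomology of a rank one sheaf, here on the complement of $n$ conjugate hyperplanes. Combining the vanishing of cohomology with bounds for Betti numbers is the usual way to reach a large fixed $q$; see Sawin~\cite{sawin1}. The difficulty is that the classical vanishing theorems for arrangements~\cite{ESV,CDO} assume non resonance conditions, which may fail for a given $A$. We prove a vanishing criterion that allows resonance, and we verify it for every subspace that is not concentrated on a subfield.

The main results, Theorems~\ref{thm:main} and~\ref{thm:sums}, are stated in Section 2. Section 3 studies the linear relations among the maps $x\mapsto x^{q^i}$ on a vector space, and Section 4 contains the vanishing criterion. In Section 5 we combine them to prove Theorem~\ref{thm:main}. Section 6 is devoted to sumsets and to the proof of Theorem~\ref{thm:sums}.

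\section{Main results}

In what follows $q$ is a prime power and $n\ge 2$. Vector spaces, affine spaces and dimensions are taken over $\F_q$, and every subfield is assumed to contain $\F_q$. The \emph{index} of a subfield $E$ of $\fqn$ is $[\fqn:E]$. Characters are multiplicative, with $\chi(0)=0$, and $\chi$ is \emph{trivial on $E$} if it equals $1$ on $E^*$.

\begin{definition}
For $0<\eps\le 1$ and $q\ge 10^8\eps^{-6}$, we set
\[
\Delta=\Delta(\eps,q,n):=\left(\frac{5000}{\eps^3\sqrt q}\right)^{\lceil \eps^3n/400\rceil}.
\]
\end{definition}

We observe that $\Delta\le 1/2$, and that $\Delta\le q^{-cn}$ for some $c=c(\eps)>0$. Our first result holds for every $n$ and every character.

\begin{theorem}\label{thm:main}
Let $0<\eps\le 1$ and $q\ge 10^8\eps^{-6}$. If $A\subseteq\fqn$ is an affine space of dimension at least $\eps n$ and $\chi$ is a non trivial character of $\fqn$, then
\[
|S(A,\chi)|\le \Delta\cdot\#A+\eps^{-2}\max_{\lambda,E}\#(A\cap\lambda E).
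\]
Here $\lambda$ runs over $\fqn^*$ and $E$ runs over the subfields of index at most $\eps^{-2}$ on which $\chi$ is trivial. The maximum is $0$ if there is no such subfield.
\end{theorem}

The last term cannot be omitted, as the example $A=\lambda E$ shows. It is absent when $n$ has no prime factor up to $\eps^{-2}$, and also when $n$ is odd and $\chi$ is quadratic. The theorem gives the following description of the large affine spaces with multiplicative structure.

\begin{corollary}\label{cor:structure}
Let $0<\eps\le 1$ and $q\ge 10^8\eps^{-6}$, and let $A\subseteq\fqn$ be an affine space of dimension at least $\eps n$. Then the following hold:
\begin{enumerate}[1.]
\item A non trivial character $\chi$ is constant on $A\setminus\{0\}$ if and only if $A\subseteq\lambda E$ for some $\lambda\ne0$ and some subfield $E$ on which $\chi$ is trivial.
\item If $A$ is not contained in a set $\lambda E$ with $E$ a proper subfield, and $q^n$ is sufficiently large in terms of $\eps$, then $A$ contains a primitive element.
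\end{enumerate}
\end{corollary}

In particular, if $n$ is odd, a vector space that is a clique in the Paley graph of order $q^n$ has dimension less than $22\,q^{-1/6}n$, whereas the square root bound gives $n/2$.

We now turn to the graphs $G_U$. Let $G_U^*$ be the graph on $\fqn^*$ in which $a$ and $b$ are adjacent when $ab\in U$, with loops allowed. It is regular of degree $\#U-1$.

\begin{corollary}\label{cor:GU}
Let $0<\eps\le 1$ and $q\ge 10^8\eps^{-6}$, and let $U\subsetneq\fqn$ be a vector space of dimension $d\ge\eps n$. Suppose that $\dim(U\cap\lambda E)\le d-j$ for every $\lambda\ne0$ and every proper subfield $E$ of index at most $\eps^{-2}$. Then every non trivial eigenvalue of $G_U^*$ has absolute value at most $(\Delta+\eps^{-2}q^{-j})q^d$. Moreover, $G_U^*$ is connected if and only if $U$ is not contained in a set $\lambda E$ with $E$ a proper subfield.
\end{corollary}

\begin{proof}
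The adjacency operator sends $\chi$ to $S(U,\chi)\overline\chi$, so the bound follows from Theorem~\ref{thm:main}. If $U$ is contained in no set $\lambda E$, we may take $j=1$. The bound is then smaller than the degree, and so $G_U^*$ is connected. If $U\subseteq\lambda E$, the proper subset $E^*\cup\lambda E^*$ of $\fqn^*$ is a union of connected components.
\end{proof}

Our second result concerns sets that need not be subspaces. Its hypothesis on $\chi$ holds for the quadratic character whenever $n$ is odd.

\begin{theorem}\label{thm:sums}
Let $0<\eps\le1$ and let $p\ge 10^{10}\eps^{-6}$ be a prime. There exist $\delta,C>0$ and an integer $k$, depending only on $p$ and $\eps$, with the following property. If $\chi$ is a character of $\F_{p^n}$ that is non trivial on every subfield of index at most $4\eps^{-2}$, then the following hold:
\begin{enumerate}[1.]
\item If $A,B\subseteq\F_{p^n}$ have at least $p^{\eps n}$ elements and $\#(A+A)\le p^{\delta n}\#A$, then
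\[
\Big|\sum_{a\in A,\ b\in B}\chi(a+b)\Big|\le Cp^{-\delta n}\,\#A\,\#B.
\]
\item If $A_1,\ldots,A_k\subseteq\F_{p^n}$ have at least $p^{\eps n}$ elements each, then
\[
\Big|\sum_{a_1\in A_1,\ldots,a_k\in A_k}\chi(a_1+\cdots+a_k)\Big|\le Cp^{-\delta n}\prod_{i=1}^k\#A_i.
\]
\end{enumerate}
\end{theorem}

Item 1 imposes no structure on $B$, and item 2 imposes none on any of the sets. The analogue of the full Paley graph conjecture would be item 2 with $k=2$, which we do not prove.

\section{Linear relations among conjugates}

In this section $q$ is arbitrary. We first reduce to vector spaces that are not concentrated on a subfield.

\begin{definition}
A non zero vector space $V\subseteq F=\F_{q^m}$ is \emph{diffuse in $F$} if $\dim(V\cap\lambda F')\le\frac34\dim V$ for every proper subfield $F'$ of $F$ and every $\lambda\in F^*$.
\end{definition}

\begin{lemma}\label{lem:reduce}
Let $V\subseteq\fqn$ be a vector space of dimension at least $\eps n>0$. There exist $\lambda\in\fqn^*$, a subfield $F=\F_{q^m}$ of index at most $\eps^{-2}$ and a vector space $V'$, diffuse in $F$, such that $\lambda V'\subseteq V$ and $(\dim V')^3/m^2\ge\eps^3n$.
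\end{lemma}

\begin{proof}
Choose $\lambda$ and $F$ maximizing $\dim(V\cap\lambda F)\sqrt e$, where $e=n/m$ is the index of $F$. Set $V'=\lambda^{-1}V\cap F$ and $t=\dim V'$. Comparing with $F=\fqn$ gives $t\sqrt e\ge\eps n$. Since $t\le n/e$, we obtain $e\le\eps^{-2}$, and also $t^3/m^2=t^3e^2/n^2\ge\eps^3n$. A proper subfield $F'$ of $F$ has index at least $2e$. By maximality, $\dim(V'\cap\lambda'F')\le t/\sqrt2\le 3t/4$ for every $\lambda'\in F^*$.
\end{proof}

Fix a vector space $V\subseteq F=\F_{q^m}$ of dimension $t\ge1$. For $0\le i<m$, let $y_i:V\to F$ be the map $x\mapsto x^{q^i}$. For $X\subseteq\{0,\ldots,m-1\}$, let $\rk X$ be the dimension of the $F$-span of the $y_i$ with $i\in X$. The next lemma provides a large independent set whose span captures few further conjugates, even after it is enlarged.

\begin{lemma}\label{lem:closure}
Suppose that $V$ is diffuse in $F$, and set $w=\lceil t/4\rceil$ and $s=\lceil m/w\rceil$. There exists $I\subseteq\{0,\ldots,m-1\}$ with $\rk I=\#I\ge w/s$ such that, for every $X\supseteq I$,
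\[
\#(X\setminus I)\le(2s-1)(\rk X-\#I).
\]
\end{lemma}

\begin{proof}
Let $F[\sigma]$ be the skew polynomial ring with $\sigma c=c^q\sigma$. It acts on $F$ by $\sigma(x)=x^q$, and it embeds in the division ring $F((\sigma^{-1}))$. The kernel of a non zero $P\in F[\sigma]$ has dimension at most $\deg P$. In particular, any $t$ consecutive maps $y_i$ are linearly independent.

Split $\{0,\ldots,m-1\}$ into the intervals $J_j=[jw,(j+1)w)\cap[0,m)$, $0\le j<s$. Fix $j\ge1$ and put $a=jw$. A \emph{relation} is a pair $(P,Q)$ in $F[\sigma]$ such that $\supp P\subseteq J_0$, $a+\supp Q\subseteq J_j$ and
\[
P(x)=Q(\sigma^ax)\quad\text{for every }x\in V.
\]
The relations are exactly the linear dependencies among the $y_i$ with $i\in J_0\cup J_j$. In a non zero relation both $P$ and $Q$ are non zero.

We claim that $P^{-1}Q$ is the same for all non zero relations. Let $(P,Q)$ and $(P',Q')$ be two of them. The equation $BP=B'P'$, with $B,B'$ of degree less than $w$, is a system of $2w-1$ linear equations over $F$ in $2w$ unknowns. Hence it has a solution with $B,B'\ne0$. Then $BQ-B'Q'$ vanishes on $\sigma^aV$ and has degree at most $2w-2<t$, so $BQ=B'Q'$. This proves the claim. If non zero relations exist, let $H_j$ be the common value of $P^{-1}Q$.

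The series $H_j$ is not a monomial. Indeed, suppose that $H_j=c\sigma^u$ and take a non zero relation $(P,Q)$. Then $a+u=a+\deg Q-\deg P$ lies between $1$ and $m-1$, and the map $x\mapsto x-cx^{q^{a+u}}$ sends $V$ into $\ker P$. Since $\dim\ker P\le w-1<t/4$, this map vanishes on a subspace of $V$ of dimension greater than $3t/4$. Its kernel in $F$ has the form $\lambda F'$, where $F'=\F_{q^{\gcd(a+u,m)}}$ is a proper subfield. This is impossible because $V$ is diffuse. Therefore
\[
H_j=c\sigma^{u}+c'\sigma^{u-g_j}+(\text{lower terms}),\qquad cc'\ne0,\quad g_j\ge1.
\]
If there is no non zero relation, put $g_j=1$.

Choose $I\subseteq J_0$ greedily, in increasing order, so that $i-g_j\notin I$ for every $i\in I$ and every $1\le j<s$. Each chosen element excludes at most $s-1$ later ones, so $\#I\ge w/s$.

Let $X\supseteq I$ and $r=\rk X-\#I$. Since $J_0$ is independent, $X\setminus I$ has at most $r$ elements in $J_0$. It remains to show that $X_j=X\cap J_j$ has at most $2r$ elements for $j\ge1$. The relations with $\supp P\subseteq I$ and $a+\supp Q\subseteq X_j$ form an $F$-vector space of dimension
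\[
D=\#I+\#X_j-\rk(I\cup X_j)\ge\#X_j-r.
\]
A relation is determined by $P$, so $\deg P$ takes $D$ distinct values $i\in I$ on the non zero elements of this space. Let $\deg P=i$. As $i-g_j\notin I$, only the leading term of $P$ contributes to the coefficients of $\sigma^{i+u}$ and $\sigma^{i+u-g_j}$ in $Q=PH_j$. Both coefficients are thus non zero, and $X_j$ contains $a+u+i$ and $a+u+i-g_j$. By the choice of $I$, these $2D$ integers are distinct. Hence $\#X_j\ge2D\ge2\#X_j-2r$, that is, $\#X_j\le2r$.
\end{proof}

\section{Rank one sheaves on hyperplane complements}

Here all varieties are over $\Fbar$, and all sheaves are constructible $\overline{\mathbb Q}_\ell$-sheaves with $\ell\nmid q$. For a finite order character $\rho$ of the tame fundamental group of $\Gm$, let $\cL_\rho$ be the associated Kummer sheaf. We write $\cL_\rho(f)$ for its pullback by a function $f$, extended by zero where $f=0$. Besides the K\"unneth formula, base change, Poincar\'e duality and Artin's vanishing theorem, we use the following standard facts.

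\begin{enumerate}[(F1)]
\item If $j:Y\to\A^N$ is an affine open subset and $\cF$ is lisse on $Y$, then $Rj_*\cF[N]$ is perverse. Its restriction to a linear subspace of codimension $h$ lies in ${}^pD^{\ge-h}$; see~\cite[4.1.3 and 4.1.10]{BBD}.
\item If a complex $K$ on $\A^N$ is equivariant for the action $\lambda\cdot x=\lambda^dx$ of $\Gm$, with $d\ge1$, then $R\Gamma(\A^N,K)$ is isomorphic to the stalk of $K$ at $0$; see~\cite{springer} or~\cite{braden}.
\item If $\cF$ is lisse on a non empty affine open subset $Y\subseteq\A^N$ and $H$ is a general affine hyperplane, then $H^i(Y,\cF)\to H^i(Y\cap H,\cF)$ is bijective for $i<N-1$ and injective for $i=N-1$. This is Deligne's weak Lefschetz theorem; see~\cite[Corollary 3.4.1]{katz2}.
\item If $Y$ is smooth and quasi-projective, and $\cF$ is lisse of rank one and of finite order prime to $q$, then the Euler characteristics satisfy $\Eu(Y,\cF)=\Eu(Y)$. This follows from~\cite[Theorem 3.2]{DL}.
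\end{enumerate}

The first lemma is the $\ell$-adic form of an inequality of D.~Cohen for complex arrangements~\cite{cohen}.

\begin{lemma}\label{lem:betti}
Let $Y$ be the complement of at most $M$ affine hyperplanes in $\A^t$, and let $\cF$ be lisse on $Y$, of rank one and of finite order prime to $q$. Then $\dim H^i(Y,\cF)\le\binom Mi$ for every $i$.
\end{lemma}

\begin{proof}
We may assume that $1\le i\le t$. Take a general flag of affine subspaces and let $Y_l$ be the intersection of $Y$ with the one of dimension $l$. By (F3), $H^i(Y,\cF)$ injects into $H^i(Y_i,\cF)$. By (F3) and Artin vanishing, the relative cohomology of the pair $(Y_i,Y_{i-1})$ is concentrated in degree $i$ and surjects onto $H^i(Y_i,\cF)$. By (F4), its dimension is $|\Eu(Y_i)-\Eu(Y_{i-1})|$.

By inclusion and exclusion, $\Eu(Y_i)-\Eu(Y_{i-1})=\sum_T(-1)^{\#T}$, where $T$ runs over the sets of hyperplanes whose intersection is non empty of codimension $i$. This is a coefficient of the characteristic polynomial of the arrangement. By the broken circuit theorem~\cite[Chapters 2 and 3]{OT}, its absolute value counts certain sets of $i$ hyperplanes, so it is at most $\binom Mi$.
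\end{proof}

\begin{definition}
A sheaf on $\A^1$ is \emph{admissible} if it has the form $\bigotimes_{b\in B}\cL_{\rho_b}(y-b)$, where $B\subset\Fbar$ is finite and at least one $\rho_b$ is non trivial.
\end{definition}

The following is a cohomological version of the P\'olya--Vinogradov method.

\begin{lemma}\label{lem:PV}
Let $u:\A^N\to\A^h$ and $\phi:\A^N\to\A^\kappa$ be affine maps, with $u$ surjective. Let $\cK=\cK_1\boxtimes\cdots\boxtimes\cK_h$ with every $\cK_i$ admissible, and let $\mathcal G$ be any sheaf on $\A^\kappa$. Then
\[
H^l_c(\A^N,u^*\cK\otimes\phi^*\mathcal G)=0\quad\text{for }l>2N-h+2\kappa.
\]
\end{lemma}

\begin{proof}
We first show that $H^l_c(B,\cK)=0$ for $l>h$ and every affine subspace $B\subseteq\A^h$. Write $B=\mu^{-1}(0)$ with $\mu:\A^h\to\A^c$ affine. Let $\cL_\psi$ be a non trivial Artin--Schreier sheaf, and consider $\cK\otimes\cL_\psi(\xi\cdot\mu(y))$ on $\A^h_y\times\A^c_\xi$. Projecting to $\A^h$, we see that its compactly supported cohomology in degree $l+2c$ is $H^l_c(B,\cK)$.

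On the other hand, for each $a\in\Fbar$ the rank one sheaf $\cK_i\otimes\cL_\psi(ay)$ is ramified at a point of $\A^1$, so its $H^2_c$ vanishes. By the K\"unneth formula, the fibres of the projection to $\A^c$ have cohomology only in degrees at most $h$. The total cohomology therefore vanishes in degrees above $h+2c$, as required.

Now let $T$ be a non empty fibre of $\phi$, of codimension $\kappa'$. Then $B=u(T)$ has dimension at least $h-\kappa'$, so $T\to B$ is an affine bundle of relative dimension at most $N-h$. Hence $H^l_c(T,u^*\cK)=0$ for $l>h+2(N-h)=2N-h$. The Leray spectral sequence for $\phi$ completes the proof.
\end{proof}

We can now prove the vanishing criterion.

\begin{proposition}\label{prop:vanish}
Let $y_0,\ldots,y_{m-1}$ be non zero linear forms on $\A^t$, with rank function $\rk$. Let $\cK_i=\bigotimes_{b\in B_i}\cL_{\rho_{i,b}}(y-b)$ be admissible sheaves, and consider the lisse sheaf $\cF=\bigotimes_iy_i^*\cK_i$ on
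\[
Y=\{x\in\A^t\,|\,y_i(x)\notin B_i\text{ for every }i\}.
\]
Suppose that $I$ is a non empty set with $\rk I=\#I$ and that, for some $C\ge0$,
\[
\#(X\setminus I)\le C(\rk X-\#I)\quad\text{for every }X\supseteq I.
\]
Then $H^l(Y,\cF)=0$ for $l<\#I/(2C+1)$.
\end{proposition}

\begin{proof}
Set $h=\#I$ and $N=t+1$. On $\A^N=\A^t\times\A^1_z$ consider the linear forms $z$ and $f_{i,b}=y_i-bz$, $b\in B_i$. Let $j:\widehat Y\to\A^N$ be the complement of their zeros. The map $(x,z)\mapsto(x/z,z)$ identifies $\widehat Y$ with $Y\times\Gm$, and the pullback of $\cF$ is
\[
\widehat\cF=\cL_{\rho_\infty}(z)\otimes\bigotimes_{i,b}\cL_{\rho_{i,b}}(f_{i,b})
\]
for a suitable $\rho_\infty$.

For $P\in\A^N$, call one of these forms \emph{incident} if it vanishes at $P$. Let $\cF_P$ be the product of the factors of $\widehat\cF$ attached to the incident forms, and let $Y_P\subseteq\A^N$ be the complement of the zeros of these forms. The remaining factors are lisse of rank one near $P$, and translation by $P$ preserves the incident forms. Moreover, $\cF_P$ is equivariant for a power of the scaling action. Hence (F2) gives
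\begin{equation}\label{eq:stalk}
(R^lj_*\widehat\cF)_P\cong H^l(Y_P,\cF_P).
\end{equation}

For each $i\in I$ choose $b_i\in B_i$ with $\rho_{i,b_i}$ non trivial. The forms $f_{i,b_i}$, $i\in I$, are independent, so they define a linear subspace $Z$ of codimension $h$. Suppose that $H^l(Y,\cF)\ne0$. Then $H^l(\widehat Y,\widehat\cF)\ne0$, so by~\eqref{eq:stalk} the sheaf $R^lj_*\widehat\cF$ has a non zero stalk at $0\in Z$. Let $l_0\le l$ be the least integer such that $\mathcal H=(R^{l_0}j_*\widehat\cF)|_Z$ is non zero. We will show that $l_0\ge h/(2C+1)$.

By the minimality of $l_0$, there is a non zero morphism
\[
\mathcal H[N-l_0]\longrightarrow (Rj_*\widehat\cF[N])|_Z.
\]
If $D$ is the dimension of the support of $\mathcal H$, the source lies in ${}^pD^{\le D-N+l_0}$. By (F1), the target lies in ${}^pD^{\ge-h}$. It follows that $D\ge N-h-l_0$. The points whose incident forms have rank greater than $h+l_0$ lie in finitely many subspaces of dimension less than $N-h-l_0$. Hence there is $P\in Z$ whose incident forms have rank at most $h+l_0$ and such that
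\begin{equation}\label{eq:nonzero}
H^{l_0}(Y_P,\cF_P)\ne0.
\end{equation}
Let $X$ be the set of indices $i$ for which some $f_{i,b}$ is incident. Then $X\supseteq I$ and, restricting the forms to $z=0$, we see that $\rk X\le h+l_0$. By hypothesis, $\kappa:=\#(X\setminus I)\le Cl_0$.

We claim that $H^{l'}(Y_P,\cF_P)=0$ for $l'<h-2\kappa$. There are two cases.
\begin{enumerate}[1.]
\item Suppose that $z(P)\ne0$. For each $i\in X$ exactly one form $f_{i,b}$ is incident, and for $i\in I$ it is $f_{i,b_i}$. Apply Lemma~\ref{lem:PV} to the dual of $\cF_P$, extended by zero, with $u=(f_{i,b_i})_{i\in I}$ and with $\phi$ given by the other $\kappa$ incident forms. The claim follows by Poincar\'e duality.
\item Suppose that $z(P)=0$. The incident forms are $z$ and all the $f_{i,b}$ with $i\in X$. In the coordinates $(x/z,z)$ we have $Y_P=Y'\times\Gm$, where $Y'$ is defined by $y_i\notin B_i$ for $i\in X$. The sheaf $\cF_P$ is the external product of $\cF'=\bigotimes_{i\in X}y_i^*\cK_i$ and a Kummer sheaf. Apply Lemma~\ref{lem:PV} on $\A^t$ to the dual of $\cF'$, with $u=(y_i)_{i\in I}$ and $\phi=(y_i)_{i\in X\setminus I}$. By duality, $H^{l'}(Y',\cF')=0$ for $l'<h-2\kappa$, and the claim follows from the K\"unneth formula.
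\end{enumerate}
From~\eqref{eq:nonzero} we conclude that $l_0\ge h-2\kappa\ge h-2Cl_0$.
\end{proof}

\section{Sums over affine spaces}

The results of Sections 3 and 4 combine to give the following estimate, valid for every $q$.

\begin{proposition}\label{prop:core}
Let $V$ be a vector space of dimension $t$ that is diffuse in $F=\F_{q^m}$. Let $a_1,\ldots,a_k\in\Fbar$ be pairwise non conjugate over $F$, let $\chi_j$ be a character of $E_j=F(a_j)$, and suppose that $\chi_1$ is non trivial. If $M=\sum_j[E_j:\F_q]$, then
\[
\Big|\sum_{x\in V}\prod_{j=1}^k\chi_j(x+a_j)\Big|\le q^t\sum_{l>t^3/(400m^2)}\binom Ml q^{-l/2}.
\]
\end{proposition}

\begin{proof}
Regard $V$ as the set of $\F_q$-points of $\A^t$. Let $Y$ be the open subset where the norms from $E_j$ to $\F_q$ of all the $x+a_j$ are non zero. The map $x\mapsto(x+a_j)_j$ sends $Y$ to the torus $T=\prod_j\mathrm{Res}_{E_j/\F_q}\Gm$. The character $\prod_j\chi_j$ of $T(\F_q)$ defines a lisse rank one sheaf on $T$ through the Lang isogeny~\cite[Sommes trig., \S1]{SGA}. Its pullback $\cF$ to $Y$ is pure of weight $0$ and has trace function $\prod_j\chi_j(x+a_j)$.

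Over $\Fbar$, the torus $T$ is a product of copies of $\Gm$, indexed by the pairs $(j,\tau)$ where $\tau:E_j\to\Fbar$ is an $\F_q$-embedding. The sheaf on $T$ becomes an external product of Kummer sheaves, and the one indexed by $(j,\tau)$ has the same order as $\chi_j$. If $\tau$ restricts to $x\mapsto x^{q^i}$ on $F$, the corresponding coordinate pulls back to $y_i+\tau(a_j)$, with $y_i$ as in Section 3. For fixed $i$ the elements $\tau(a_j)$ are distinct, because $a_j$ generates $E_j$ over $F$ and the $a_j$ are non conjugate. Thus $Y$ is the complement of at most $M$ hyperplanes, and $\cF=\bigotimes_iy_i^*\cK_i$ with every $\cK_i$ admissible. The same holds for the dual sheaf $\cF^\vee$.

Take $w$, $s$ and $I$ from Lemma~\ref{lem:closure}. Proposition~\ref{prop:vanish}, with $C=2s-1$, gives $H^l(Y_{\Fbar},\cF^\vee)=0$ for $l<\#I/(4s-1)$. Since $w\ge t/4$ and $s\le5m/t$, we have
\[
\frac{\#I}{4s-1}>\frac{w}{4s^2}\ge\frac{t^3}{400m^2}.
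\]
By duality and Lemma~\ref{lem:betti}, the space $H_c^{2t-l}(Y_{\Fbar},\cF)$ vanishes for $l\le t^3/(400m^2)$ and has dimension at most $\binom Ml$ for every $l$. By Deligne's theorem~\cite[Corollaire 3.3.4]{weil2}, the eigenvalues of Frobenius on it have absolute value at most $q^{t-l/2}$. The result follows from the Grothendieck trace formula.
\end{proof}

We record the form in which this will be used.

\begin{lemma}\label{lem:cosets}
Let $0<\eps\le1$ and $q\ge10^8\eps^{-6}$, and let $A\subseteq\fqn$ be an affine space of dimension at least $\eps n$. There exist $\lambda\ne0$, a subfield $F$ of index at most $\eps^{-2}$ and a vector space $V'\subseteq F$ such that $A$ is a disjoint union of sets $\lambda(c+V')$. Moreover, the following hold for every $c,c'\in\fqn$ and every character $\chi$ that is non trivial on $F(c)$:
\begin{enumerate}[1.]
\item $\left|\sum_{x\in V'}\chi(x+c)\right|\le\Delta\cdot\#V'$;
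\item $\left|\sum_{x\in V'}\chi(x+c)\overline\chi(x+c')\right|\le\Delta\cdot\#V'$ if $c$ and $c'$ are not conjugate over $F$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $A=a+V$ and take $\lambda$, $F$ and $V'$ from Lemma~\ref{lem:reduce}. In both items Proposition~\ref{prop:core} applies with $M\le2n$, and only the terms with $l\ge r:=\lceil\eps^3n/400\rceil$ occur. For these terms,
\[
\binom Mlq^{-l/2}\le\left(\frac{6n}{l\sqrt q}\right)^l\le\theta^l,\qquad\text{where }\theta=\frac{2400}{\eps^3\sqrt q}<\frac14.
\]
Finally, $\sum_{l\ge r}\theta^l\le(2\theta)^r\le\Delta$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Decompose $A$ as in Lemma~\ref{lem:cosets}. The sets $\lambda(c+V')$ for which $\chi$ is non trivial on $F(c)$ contribute at most $\Delta\cdot\#A$ in total. Each of the others is contained in $A\cap\lambda E$, where $E=F(c)$ is a subfield containing $F$ on which $\chi$ is trivial. There are at most $\eps^{-2}$ subfields containing $F$, and all of them have index at most $\eps^{-2}$. This gives the stated bound.\qed

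\subsection{Proof of Corollary~\ref{cor:structure}}
We use that $\#(A\cap\lambda E)\le\#A/q$ whenever $A\not\subseteq\lambda E$.
\begin{enumerate}[1.]
\item The condition is clearly sufficient. If it fails, Theorem~\ref{thm:main} gives
\[
|S(A,\chi)|\le\left(\frac12+\frac{1}{\eps^2q}\right)\#A<\#A-1,
\]
and so $\chi$ is not constant on $A\setminus\{0\}$.
\item Decompose $A$ as in Lemma~\ref{lem:cosets}, and let $A'$ be the union of the sets $\lambda(c+V')$ with $F(c)=\fqn$. The other sets lie in at most $\eps^{-2}$ spaces $\lambda E$ with $E$ proper, so $\#A'\ge\#A/2\ge2$. For every non trivial $\chi$, the lemma gives $|\sum_{x\in A'}\chi(x)|\le\Delta\cdot\#A'$. The indicator function of the primitive elements is a positive multiple of
\[
\sum_{d\mid q^n-1}\frac{\mu(d)}{\varphi(d)}\sum_{\operatorname{ord}\chi=d}\chi .
\]
Hence $A'$ contains a primitive element if $W\Delta<1/2$, where $W$ is the number of squarefree divisors of $q^n-1$. This holds for large $q^n$, because $W=(q^n)^{o(1)}$ and $\Delta\le(q^n)^{-c(\eps)}$.\qed
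\end{enumerate}

\section{Sumsets}

In this section $\eps$, $p$ and $\chi$ are as in Theorem~\ref{thm:sums}, and $N=p^n$. Implied constants depend only on $p$ and $\eps$, and we may assume that $N$ is large. For $\tau>0$, let $\cM(\tau)$ be the set of functions $\mu:\F_N\to[0,N^{-\tau}]$ with total mass at most $1$. Convolutions are additive, norms refer to the counting measure, and $\Lambda(\mu):=\sum_x\mu(x)\chi(x)$.

We need the polynomial Freiman--Ruzsa theorem of Gowers, Green, Manners and Tao~\cite{GGMT}, in the following form.

\begin{lemma}\label{lem:PFR}
There is $C_1=C_1(p)$ with the following property. If $A\subseteq\F_p^n$ is non empty and $\#(A+A)\le K\#A$, then $A$ is covered by at most $(2K)^{C_1}$ cosets of a subspace $H$ with $\#H\le\#A$.
\end{lemma}

The results of Section 5 enter through the next lemma.

\begin{lemma}\label{lem:bilinear}
There is $c_0>0$, depending only on $p$ and $\eps$, with the following property. If $\alpha$ is supported on a coset of an $\F_p$-subspace $H$ with $\#H\ge N^{\eps/2}$, and $\beta\in\cM(\eps)$, then
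\[
|\Lambda(\alpha*\beta)|\ll N^{-c_0}\|\alpha\|_2\sqrt{\#H}.
\]
\end{lemma}

\begin{proof}
Let $A$ be the coset. Apply Lemma~\ref{lem:cosets} to $A$, with $q=p$ and with $\eps/2$ in place of $\eps$. Then $F$ has index $e\le4\eps^{-2}$, so $\chi$ is non trivial on $F$. By the Cauchy--Schwarz inequality,
\[
|\Lambda(\alpha*\beta)|^2\le\|\alpha\|_2^2\sum_{c}\sum_{y,y'}\beta(y)\beta(y')\Big|\sum_{x\in V'}\chi\left(x+c+\tfrac y\lambda\right)\overline\chi\left(x+c+\tfrac{y'}\lambda\right)\Big|,
\]
where $c$ indexes the parts $\lambda(c+V')$ of $A$. Given $c$ and $y$, there are at most $e$ elements $y'$ for which $c+y/\lambda$ and $c+y'/\lambda$ are conjugate over $F$. We bound these terms trivially and use item 2 of Lemma~\ref{lem:cosets} for the others. The right side is then at most $\|\alpha\|_2^2\,\#H\left(\Delta(\eps/2,p,n)+eN^{-\eps}\right)$.
\end{proof}

The following flattening lemma is of the standard kind used by Bourgain and Gamburd~\cite{BG}.

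\begin{lemma}\label{lem:flat}
There is $C_2=C_2(p)$ with the following property. If $K\ge2$ and $\mu,\nu\in\cM(\tau)$ satisfy $\|\mu*\nu\|_2^2\ge K^{-1}N^{-\tau}$, then $\mu$ has mass at least $K^{-C_2}$ on a coset of a subspace $H$ with $\#H\le K^{C_2}N^\tau$.
\end{lemma}

\begin{proof}
By Parseval's identity, $\|\mu*\nu\|_2^2\le\|\mu*\mu\|_2\|\nu*\nu\|_2$. Since $\|\nu*\nu\|_2\le\|\nu\|_2\le N^{-\tau/2}$, we obtain $\|\mu*\mu\|_2\ge K^{-1}N^{-\tau/2}$.

Let $A$ be the set where $\mu\ge(4K)^{-2}N^{-\tau}$, and let $\mu_A$ be the restriction of $\mu$ to $A$. Then $\#A\le16K^2N^\tau$ and $\|\mu-\mu_A\|_2\le(4K)^{-1}N^{-\tau/2}$. Hence $\|\mu_A*\mu_A\|_2\ge(2K)^{-1}N^{-\tau/2}$, and the additive energy of $A$ satisfies
\[
(\#A)^3\ge\|1_A*1_A\|_2^2\ge\frac{N^{3\tau}}{4K^2}\ge K^{-O(1)}(\#A)^3.
\]
The Balog--Szemer\'edi--Gowers theorem~\cite[Section 2.5]{TV} now gives $A'\subseteq A$ with $\#A'\ge K^{-O(1)}N^\tau$ and $\#(A'+A')\le K^{O(1)}\#A'$. By Lemma~\ref{lem:PFR}, some coset of a subspace $H$ with $\#H\le\#A$ contains at least $K^{-O(1)}N^\tau$ elements of $A$. This coset has the required mass.
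\end{proof}

\subsection{Proof of Theorem~\ref{thm:sums}}
We begin with item 1. By Lemma~\ref{lem:PFR}, the set $A$ is covered by at most $R=(2N^\delta)^{C_1}$ cosets of a subspace $H$ with $\#H\le\#A$. If $\delta$ is small, then $\#H\ge\#A/R\ge N^{\eps/2}$. The restriction $\alpha$ of $1_A/\#A$ to any of these cosets satisfies $\|\alpha\|_2^2\,\#H\le1$. By Lemma~\ref{lem:bilinear} with $\beta=1_B/\#B$, the normalized sum is $O(RN^{-c_0})$. This is $O(N^{-\delta})$ for small $\delta$.

For item 2, let $\mathcal P(\tau)$ be the following statement: there exist $k$ and $\delta>0$ such that $|\Lambda(\mu_1*\cdots*\mu_k)|\ll N^{-\delta}$ for all $\mu_1,\ldots,\mu_k\in\cM(\tau)$. We have to prove $\mathcal P(\eps)$. The classical bound $|\Lambda(\mu*\nu)|\le\sqrt N\|\mu\|_2\|\nu\|_2$ shows that $\mathcal P(\tau)$ holds for $\tau>1/2$.

Choose $\eta>0$ such that $K=N^{2\eta}$ satisfies $K^{C_2}\le N^{\eps/2}$ and $K^{3C_2/2}\le N^{c_0/2}$. Since $\eta$ does not depend on $\tau$, it suffices to show that $\mathcal P(\tau+\eta)$ implies $\mathcal P(\tau)$ for $\tau\ge\eps$.

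Let $\mu\in\cM(\tau)$. As long as possible, choose a coset of a subspace $H$ with $\#H\le K^{C_2}N^\tau$ that carries mass at least $K^{-C_2}$, and remove the part of $\mu$ supported on it. After at most $K^{C_2}$ steps we are left with a function $\mu^\flat\in\cM(\tau)$. Each removed part $\alpha$ has $\#H\ge K^{-C_2}N^\tau\ge N^{\eps/2}$ and $\|\alpha\|_2^2\,\#H\le K^{C_2}$. Therefore, for every $\beta,\nu\in\cM(\tau)$, Lemmas~\ref{lem:bilinear} and~\ref{lem:flat} give
\begin{equation}\label{eq:split}
|\Lambda((\mu-\mu^\flat)*\beta)|\ll N^{-c_0/2}\qquad\text{and}\qquad\|\mu^\flat*\nu\|_2^2<N^{-\tau-2\eta}.
\end{equation}

Let $k$ be given by $\mathcal P(\tau+\eta)$, and let $\mu_1,\ldots,\mu_{2k}\in\cM(\tau)$. The class $\cM(\tau)$ is closed under convolution. By the first estimate in~\eqref{eq:split}, replacing $\mu_1,\mu_3,\ldots,\mu_{2k-1}$ one at a time by $\mu_1^\flat,\mu_3^\flat,\ldots,\mu_{2k-1}^\flat$ changes $\Lambda(\mu_1*\cdots*\mu_{2k})$ by $O(kN^{-c_0/2})$.

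By the second estimate, the function $\nu_j=\mu_{2j-1}^\flat*\mu_{2j}$ has mass at most $N^{-\eta}$ on the set where $\nu_j>N^{-\tau-\eta}$. Removing this part from each $\nu_j$ changes $\Lambda(\nu_1*\cdots*\nu_k)$ by at most $kN^{-\eta}$, and it leaves $k$ functions in $\cM(\tau+\eta)$. Hence $\mathcal P(\tau)$ holds with $2k$ summands.\qed

\medskip

We close with a comment on what remains open.

\begin{remark}
The vanishing of cohomology behind Proposition~\ref{prop:core} holds for every $q$. The size of $q$ is needed only to absorb the Betti numbers $\binom Ml$, and we have not tried to optimize the threshold $10^8\eps^{-6}$. Our method gives no new bound over small fields such as $\F_3$. It also does not bound the clique number of a Paley graph: for $n$ large and odd, Theorem~\ref{thm:sums} shows only that a clique $A$ with at least $p^{\eps n}$ vertices must satisfy $\#(A+A)>p^{\delta n}\#A$.
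\end{remark}

\begin{thebibliography}{99}

\bibitem{AY} S.~Asgarli and C.~H.~Yip, Van Lint--MacWilliams' conjecture and maximum cliques in Cayley graphs over finite fields, \emph{J. Combin. Theory Ser. A} 192 (2022), 105667.

\bibitem{BBD} A.~Beilinson, J.~Bernstein and P.~Deligne, Faisceaux pervers, \emph{Ast\'erisque} 100 (1982).

\bibitem{BG} J.~Bourgain and A.~Gamburd, Uniform expansion bounds for Cayley graphs of $\mathrm{SL}_2(\F_p)$, \emph{Ann. of Math.} 167 (2008), 625--642.

\bibitem{braden} T.~Braden, Hyperbolic localization of intersection cohomology, \emph{Transform. Groups} 8 (2003), 209--216.

\bibitem{chang1} M.-C.~Chang, On a question of Davenport and Lewis and new character sum bounds in finite fields, \emph{Duke Math. J.} 145 (2008), 409--442.

\bibitem{chang2} M.-C.~Chang, Character sums in finite fields, in \emph{Finite fields: theory and applications}, Contemp. Math. 518, Amer. Math. Soc., 2010.

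\bibitem{cohen} D.~C.~Cohen, Morse inequalities for arrangements, \emph{Adv. Math.} 134 (1998), 43--45.

\bibitem{CDO} D.~C.~Cohen, A.~Dimca and P.~Orlik, Nonresonance conditions for arrangements, \emph{Ann. Inst. Fourier} 53 (2003), 1883--1896.

\bibitem{SGA} P.~Deligne, \emph{Cohomologie \'etale} (SGA $4\frac12$), Lecture Notes in Math. 569, Springer, 1977.

\bibitem{weil2} P.~Deligne, La conjecture de Weil II, \emph{Publ. Math. IH\'ES} 52 (1980), 137--252.

\bibitem{DL} P.~Deligne and G.~Lusztig, Representations of reductive groups over finite fields, \emph{Ann. of Math.} 103 (1976), 103--161.

\bibitem{ESV} H.~Esnault, V.~Schechtman and E.~Viehweg, Cohomology of local systems on the complement of hyperplanes, \emph{Invent. Math.} 109 (1992), 557--561.

\bibitem{GR} J.~Godard and L.~Reis, Graphs from quadratic forms and vector spaces over finite fields, arXiv:2605.21866.

\bibitem{GGMT} W.~T.~Gowers, B.~Green, F.~Manners and T.~Tao, Marton's conjecture in abelian groups with bounded torsion, arXiv:2404.02244.

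\bibitem{HP} B.~Hanson and G.~Petridis, Refined estimates concerning sumsets contained in the roots of unity, \emph{Proc. Lond. Math. Soc.} 122 (2021), 353--358.

\bibitem{katz1} N.~M.~Katz, An estimate for character sums, \emph{J. Amer. Math. Soc.} 2 (1989), 197--200.

\bibitem{katz2} N.~M.~Katz, Affine cohomological transforms, perversity, and monodromy, \emph{J. Amer. Math. Soc.} 6 (1993), 149--222.

\bibitem{OT} P.~Orlik and H.~Terao, \emph{Arrangements of hyperplanes}, Springer, 1992.

\bibitem{reis} L.~Reis, Paley-like graphs over finite fields from vector spaces, arXiv:2210.03236.

\bibitem{reis2} L.~Reis, Character sums over affine spaces and applications, \emph{Finite Fields Appl.} 83 (2022), 102067.

\bibitem{sawin1} W.~Sawin, Square-root cancellation for sums of factorization functions over short intervals in function fields, \emph{Duke Math. J.} 170 (2021), 997--1026.

\bibitem{sawin2} W.~Sawin and M.~Shusterman, Short sums of trace functions over function fields and their applications, preprint, 2025.

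\bibitem{SS} T.~Schoen and I.~D.~Shkredov, Character sums estimates and an application to a problem of Balog, \emph{Indiana Univ. Math. J.} 71 (2022).

\bibitem{springer} T.~A.~Springer, A purity result for fixed point varieties in flag manifolds, \emph{J. Fac. Sci. Univ. Tokyo Sect. IA Math.} 31 (1984), 271--282.

\bibitem{TV} T.~Tao and V.~Vu, \emph{Additive combinatorics}, Cambridge University Press, 2006.

\end{thebibliography}

\end{document}
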